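\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=0.9in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{exmp}{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pA}{\mathsf{A}}
\newcommand{\pU}{\mathsf{U}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\pb}{\mathsf{b}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\DG}{\operatorname{Diag}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\rad}{\operatorname{rad}}

\begin{document}

\title[Spectral factorization over free groups]{Generalized Matrix Spectral Factorization over Integral Group Rings of Free Groups and Applications to $4$-Manifolds}
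\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a free group. We prove that every invertible Hermitian matrix $\pA$ over $\Z[F]$ with indefinite augmentation $\eps(\pA)$ factorizes as $\pU\eps(\pA)\pU^\star$ with $\pU$ invertible over $\Z[F]$. There is no further restriction on the size or signature of $\pA$, and none on the rank of $F$. This is the statement conjectured by Hambleton and Teichner for the infinite cyclic group, now for all free groups. Consequently, every closed oriented $4$-manifold with free fundamental group and indefinite intersection form is $s$-cobordant to the connected sum of a simply connected manifold and copies of $S^1\times S^3$. We also derive an unknotting theorem for surfaces in simply connected $4$-manifolds.
\end{abstract}

\maketitle

\section{Introduction, Motivations and Main Results}

A closed oriented $4$-manifold with free fundamental group $F$ is governed by its equivariant intersection form, which is an invertible Hermitian matrix over $\Z[F]$. Whether the manifold splits into a simply connected piece and copies of $S^1\times S^3$ is therefore a question about factorizing this matrix. To construct framelets, Diao, Han and Lu \cite{dhl} factorize indefinite Hermitian matrices of Laurent polynomials as $\pU\DG(1,-1)\pU^\star$. We study the analogous factorization with integer coefficients and noncommuting variables, where it solves the splitting problem for all indefinite forms.

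\subsection{Main result on generalized matrix spectral factorization}

For $a=\sum_g a_gg\in\Z[F]$, put $a^\star:=\sum_g a_gg^{-1}$ and $\eps(a):=\sum_g a_g$. For a matrix $\pA$, the matrix $\pA^\star$ is the transpose with $\star$ applied to each entry, and $\eps(\pA)$ is defined entrywise. We call $\pA$ \emph{Hermitian} if $\pA^\star=\pA$. In that case $\eps(\pA)$ is a symmetric integer matrix.

\begin{theorem}\label{thm:main}
Let $F$ be a free group and let $\pA\in\GL_r(\Z[F])$ be Hermitian. If $\eps(\pA)$ is indefinite, then there is $\pU\in\GL_r(\Z[F])$ such that
\begin{equation}\label{eq:main}
\pA=\pU\,\eps(\pA)\,\pU^\star\qquad\text{and}\qquad \eps(\pU)=I.
\end{equation}
\end{theorem}

A form satisfying \eqref{eq:main} is said to be \emph{extended} from $\Z$. By the classification of indefinite unimodular lattices \cite[Chapter II]{mh}, the matrices in Theorem~\ref{thm:main} are classified up to congruence by the size, signature and parity of $\eps(\pA)$. In the odd case, the middle factor can be replaced by a diagonal matrix with entries $\pm1$.

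Indefiniteness cannot be dropped, since there is a definite $4\times4$ matrix over $\Z[t^{\pm1}]$ which is not extended \cite{ht}. Theorem~\ref{thm:main} shows that any definite matrix becomes extended after adding one diagonal entry $\pm1$ of the opposite sign.

\subsection{Applications to $4$-manifolds}

Manifolds are topological and connected, and embedded surfaces are locally flat.

\begin{theorem}\label{thm:mfd}
Let $X$ be a closed oriented $4$-manifold whose fundamental group is free of rank $n$ and whose intersection form is indefinite. Then there is a closed simply connected $4$-manifold $X_0$ such that $X$ is $s$-cobordant, and hence homotopy equivalent, to
\[
X_0\,\#\,n(S^1\times S^3).
\]
For $n=1$ these two manifolds are homeomorphic.
\end{theorem}

Thus $X$ is determined up to $s$-cobordism by $n$, its second Betti number, its signature, the parity of its form and its Kirby--Siebenmann invariant. The cyclic case of Theorem~\ref{thm:main} also has the following consequence.

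\begin{theorem}\label{thm:surf}
Let $X$ be a closed simply connected $4$-manifold. Let $\Sigma_0,\Sigma_1\subset X$ be closed orientable surfaces of genus $q$ whose complements have infinite cyclic fundamental group. If $q\ge1$, or if the intersection form of $X$ is indefinite, then $\Sigma_0$ and $\Sigma_1$ are topologically ambiently isotopic.
\end{theorem}

\subsection{Paper structure}

Section~\ref{sec:ex} reviews earlier work and gives two examples. Section~\ref{sec:fac} treats the factorization problem first over a field, then at one prime, and finally over $\Z$, which proves Theorem~\ref{thm:main}. Theorems~\ref{thm:mfd} and~\ref{thm:surf} are deduced in Section~\ref{sec:top}.

\section{Motivation and Examples}\label{sec:ex}

\subsection{Earlier work on extended forms}

For complex Laurent polynomials, indefinite spectral factorization is studied in \cite{dj,dh,dhl}. Over $\Z[t^{\pm1}]$, Hambleton and Teichner \cite{ht} proved \eqref{eq:main} when $r-|\sigma|\ge6$, where $\sigma$ is the signature, and conjectured it for all indefinite forms. Kawauchi \cite{kaw} published a topological argument for that conjecture. For $X=S^4$, Theorem~\ref{thm:surf} was stated by Hillman and Kawauchi \cite{hk}, who reduced it to the splitting problem. Conway and Powell \cite{cp} later proved that case for $q\ne1,2$ and treated the two remaining genera as open. Our algebraic proof is independent of \cite{kaw}, and we claim no priority for the cyclic case of Theorem~\ref{thm:main}.

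The contribution of this paper is the case of arbitrary free groups. Here splitting was known after adding an unspecified number of copies of $S^2\times S^2$ \cite{chr}. The cancellation theorems of \cite{cs,khan}, which remove such summands, concern polycyclic-by-finite and virtually abelian groups. They rest on stable range estimates for Noetherian rings, and $\Z[F]$ is not Noetherian when $F$ is noncyclic. For such $F$ we know of no earlier result giving \eqref{eq:main} under any lower bound on $r-|\sigma|$. Theorem~\ref{thm:main} gives it under the optimal bound $r-|\sigma|\ge2$.

The method of \cite{dhl} has three parts. Elementary congruences shorten a matrix until it is constant. The zeros of the determinant are removed one at a time. A remaining scalar factor $\pp$ is written as a difference of Hermitian squares $\pp_1\pp_1^\star-\pp_2\pp_2^\star$ and absorbed through the identity
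\begin{equation}\label{eq:dos}
\begin{bmatrix}\pp_1&\pp_2^\star\\ \pp_2&\pp_1^\star\end{bmatrix}\DG(1,-1)
\begin{bmatrix}\pp_1&\pp_2^\star\\ \pp_2&\pp_1^\star\end{bmatrix}^\star=\pp\,\DG(1,-1).
\end{equation}
Our proof resembles this plan, with prime numbers in place of zeros. Elementary moves give a factorization over $\Q$, its denominators are removed one prime at a time, and the matrices in \eqref{eq:dos} remove the last prime.

Several ideas are borrowed. Our moves are an algebraic form of the handle exchanges in splitting theorems such as Cappell's \cite{cap}. The delays defined below are the degree-one factors of paraunitary filter banks \cite{vai}. Lifting generators from characteristic $p$ is the method of Seshadri and Bass for projective modules \cite{ses,bass}. The induction on the largest prime is modelled on Tate's computation of $K_2(\Q)$, and \eqref{eq:stein} is a form of the Steinberg relation; see \cite{mil} for both. Lemma~\ref{lem:quillen} is a variant of Quillen's patching argument \cite{qui}.

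\subsection{Illustrative examples}

\begin{exmp}
Let $F$ be free on $g,h$ and put $\pb:=15+10g+6h$. Then $\pb^\star\pb\equiv\pb\pb^\star\equiv1\pmod{30}$, so the matrices
\[
\pA=\begin{bmatrix}30&\pb\\ \pb^\star&(\pb^\star\pb-1)/30\end{bmatrix},\qquad
\pA^{-1}=\begin{bmatrix}(1-\pb\pb^\star)/30&\pb\\ \pb^\star&-30\end{bmatrix}
\]
have entries in $\Z[F]$. Completing the square reduces $\pA$ to $\DG(30,-1/30)$, with denominators at the primes $2$, $3$ and $5$. Since $\eps(\pA)$ is even with determinant $-1$, Theorem~\ref{thm:main} shows that $\pA$ is congruent over $\Z[F]$ to $\left[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right]$.
\end{exmp}

\begin{exmp}
For $g\in F$ and $c\in\Q^\times$, the elements $\pp_1=(1+c)/2$ and $\pp_2=(1-c)g/2$ express $c$ as a difference of Hermitian squares. The corresponding matrix in \eqref{eq:dos} is
\begin{equation}\label{eq:mg}
m_g(c):=I+(c-1)\Pi_g,\qquad \Pi_g:=\frac12\begin{bmatrix}1&-g^{-1}\\-g&1\end{bmatrix}=\Pi_g^2 .
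\end{equation}
It multiplies the form $\DG(1,-1)$ by $c$, and $m_g(c)m_g(c')=m_g(cc')$.
\end{exmp}

\section{Factorization of Hermitian Matrices over Free Groups}\label{sec:fac}

The entries of $\pA$ and $\pA^{-1}$ involve only finitely many generators. We may therefore assume that $F$ has a finite nonempty basis $S$.

\subsection{Hermitian modules, cores and delays}

Let $R$ be $\Z$, a localization $\Z_{(p)}$, or a field of any characteristic. A \emph{Hermitian module} is a left module $L=R[F]^r$ of row vectors with a form $\lambda(x,y)=x\pA y^\star$, where $\pA$ is invertible and Hermitian. Linear maps are written on the right, and isometries are bijective. Let $(x,y)\in R$ be the coefficient of the identity in $\lambda(x,y)$. This symmetric bilinear form satisfies
\[
(gx,gy)=(x,y),\qquad \lambda(x,y)=\sum_{g\in F}(x,gy)\,g .
\]
The symbol $\perp$ refers to $(\cdot,\cdot)$. For $R[F]$-submodules it agrees with orthogonality under $\lambda$. We view vectors as finitely supported functions $F\to R^r$. Since $\pA$ is invertible, the functionals $(x,\cdot)$ are exactly the finitely supported $R$-linear functionals on $L$.

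A \emph{core} of $L$ is an $R$-submodule $W$ such that $L$ is the orthogonal direct sum of the translates $gW$, $g\in F$. An $R$-basis of a core is an $R[F]$-basis of $L$ with constant Gram matrix. So our task is to find a core.

A free $R$-module $V$ of finite rank with a symmetric form gives $V[F]:=R[F]\otimes_RV$, with $\lambda(av,bw)=(v,w)ab^\star$. Suppose that the form is nonsingular. Let $\cU(V)$ be the group of isometries $\gamma$ of $V[F]$ with $\eps(\gamma)=I$. The map $\eps:V[F]\to V$ sends each core isometrically onto $V$. Hence
\begin{equation}\label{eq:cores}
\text{each core of $V[F]$ equals $V\gamma$ for exactly one $\gamma\in\cU(V)$.}
\end{equation}
Over a field, let $u\in V$ with $(u,u)\ne0$, and let $P_u$ be the orthogonal projection onto its span. The \emph{delays} along $u$ are
\[
\delta_u(g):=I+(g-1)P_u\in\cU(V),\qquad g\in F .
\]

We use the following theorem of Cohn \cite{cohn1,cohn2}; see also \cite{bass}. If $k$ is a field, every finitely generated submodule of a free $k[F]$-module is free. Moreover, any two bases of $k[F]^m$ are connected by finitely many operations
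\begin{equation}\label{eq:elem}
u_i\mapsto u_i+cg\,u_j\quad(i\ne j),\qquad u_i\mapsto cg\,u_i,\qquad\text{where }c\in k^\times,\ g\in F.
\end{equation}

\subsection{Factorization over a field}

In this subsection $L$ is a Hermitian module over $k[F]$, where $k$ is a field.

\begin{theorem}\label{thm:field}
The module $L$ has a core.
\end{theorem}

The proof takes place on the Cayley tree of $F$, whose edges are the pairs $\{g,gs\}$ with $s\in S$. Removing an edge divides $F$ into two \emph{half-trees} $E$ and $E^c$. For $s\in S^{\pm1}$, let $T_s$ be the set of reduced words beginning with $s$. Every half-tree equals $gT_s$ for a unique pair $(g,s)$, and $T_s^c=sT_{s^{-1}}$. We need two facts.
\begin{enumerate}
\item[(T1)] Two half-trees are nested, or disjoint, or have disjoint complements.
\item[(T2)] If $E\cap gE=\emptyset$, there is a half-tree $E'$ with $E\subsetneq E'$ and $gE\subsetneq E'^c$.
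\end{enumerate}
If (T2) failed, $E$ and $gE$ would be complementary or would be two different branches at one vertex. In both cases they would lie in different orbits.

A \emph{partial cut} of $L$ is a family of subspaces $H_E$, indexed by the half-trees, such that
\begin{enumerate}
\item[(C1)] $H_{gE}=gH_E$;
\item[(C2)] $H_E\perp H_{E'}$ whenever $E\cap E'=\emptyset$;
\item[(C3)] for some constant $c$, each $H_E$ contains all vectors supported at distance greater than $c$ from $E^c$.
\end{enumerate}
It is a \emph{cut} if $H_{E^c}=H_E^\perp$ for all $E$. By (C2), a cut is monotone: $E\subseteq E'$ implies $H_E\subseteq H_{E'}$.

Right multiplication by a fixed matrix moves supports a bounded distance. So (C3) does not depend on the basis, and all vectors of $H_{E^c}^\perp$ are supported within a bounded distance of $E$. In particular, $H_{E^c}^\perp/H_E$ and $H_E\cap H_{E^c}$ have finite dimension.

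Call $y\in L$ \emph{admissible at $E$} if $y\notin H_E$ and $y\in H_{E'}$ for all $E'\supsetneq E$. For any $y$ and $E$, the set
\[
\mathcal E(y,E):=\{E'\supseteq E: y\notin H_{E'}\}
\]
is finite. Indeed, the edge defining such an $E'$ separates a fixed vertex of $E$ from some vertex within distance $c$ of the support of $y$. Taking a maximal member of this set, we obtain:
\begin{equation}\label{eq:push}
\text{if $y\notin H_E$, then $y$ is admissible at some $E'\supseteq E$.}
\end{equation}
Also, (T2), (C1) and (C2) give:
\begin{equation}\label{eq:self}
\text{if $y$ is admissible at $E$ and $E\cap gE=\emptyset$, then $(y,gy)=0$.}
\end{equation}

Let $H$ be a cut and let $y$ be admissible at $E$. The \emph{move} along $y$ replaces $H_E$ by $H_E+ky$ and $H_{E^c}$ by $H_{E^c}\cap y^\perp$. It changes their translates accordingly and leaves all other subspaces as they are.

\begin{lemma}\label{lem:cut}
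Cuts exist, and a move turns a cut into a cut. Any two cuts are connected by finitely many moves, and every move can be undone by a single move.
\end{lemma}

\begin{proof}
For large $c$, the spaces of vectors described in (C3) form a partial cut. By finite dimensionality it is contained in a maximal partial cut $H$. This $H$ is monotone, since the spaces $\sum_{E'\subseteq E}H_{E'}$ also form a partial cut. Suppose that $y\in H_{E^c}^\perp\setminus H_E$. By \eqref{eq:push} and monotonicity, we may enlarge $E$ so that $y$ is also admissible at $E$. Then $y\perp H_{E'}$ for all $E'\subseteq E^c$. By \eqref{eq:self}, adjoining $gy$ to $H_{gE}$ for all $g$ gives a larger partial cut, which is a contradiction. So $H$ is a cut.

Consider a move along $y$ at $E$. Conditions (C1) and (C3) persist. If $E'\subsetneq E^c$, then $y\in H_{E'^c}=H_{E'}^\perp$. Together with \eqref{eq:self}, this gives (C2). The spaces $H_E+ky$ and $H_{E^c}\cap y^\perp$ are each other's orthogonal complements. So the result is a cut.

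For cuts $H,H'$ put
\[
d(H,H'):=\sum_{s\in S^{\pm1}}\dim H'_{T_s}/(H'_{T_s}\cap H_{T_s})<\infty .
\]
If $d(H,H')=0$, then $H'_E\subseteq H_E$ for all $E$, and taking orthogonal complements gives $H=H'$. Otherwise choose $y\in H'_E\setminus H_E$. After enlarging $E$, the vector $y$ is admissible at $E$ for $H$. The move along $y$ enlarges $H_E\cap H'_E$ by one dimension. It does not change $H_{E^c}\cap H'_{E^c}$, because $y\perp H'_{E^c}$. Thus $d(H,H')$ moves lead from $H$ to $H'$. Finally, if $H'$ arises from $H$ by one move, then $d(H',H)=1$.
\end{proof}

For a cut $H$, put $\rad_E:=H_E\cap H_{E^c}$. A functional vanishing on $H_E+H_{E^c}$ is finitely supported by (C3), so it is given by a vector of $\rad_E$. Hence
\[
H_E+H_{E^c}=\rad_E^\perp .
\]
It follows that a move along $y$ at $E$ changes $\rad_E$ into a space $\rad'_E$ with
\begin{equation}\label{eq:rad}
\rad_E'=\rad_E\cap\, y^\perp\subsetneq\rad_E\ \text{ if }y\notin H_E+H_{E^c},\qquad
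\rad_E'\supseteq\rad_E\ \text{ otherwise}.
\end{equation}
A cut is \emph{regular} if $\rad_E=0$ for all $E$, that is, if $L=H_E\oplus H_{E^c}$ for all $E$.

\begin{lemma}\label{lem:reg}
The formula $H_E=\bigoplus_{g\in E}gW$ gives a bijection between cores $W$ and regular cuts $H$. Every move at $T_s$ from such a cut is the move along some $y\in W$. If $(y,y)\neq0$, it leads to the regular cut of $W\delta_y(s^{-1})$. If $(y,y)=0$, it leads to a cut with $\rad_{T_s}=ky$.
\end{lemma}

\begin{proof}
A core clearly gives a regular cut. Conversely, let $H$ be regular and put $W:=\bigcap_sH_{T_s}^\perp$, where $s$ runs over $S^{\pm1}$. The spaces $H_{T_s}$ are pairwise orthogonal and each is an orthogonal summand. So we have orthogonal decompositions
\[
L=W\oplus\bigoplus_sH_{T_s},\qquad H_{T_s^c}=W\oplus\bigoplus_{s'\ne s}H_{T_{s'}} .
\]
Substitute translates of the second identity repeatedly into the first. This writes $L$ as the orthogonal sum of the $gW$ with $|g|\le n$ and of spaces $H_E$ with $E$ at distance $n+1$ from the identity. By (C3), a given vector is orthogonal to the latter spaces when $n$ is large. So $W$ is a core, and its cut is $H$.

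A vector admissible at $T_s$ lies in $H_{T_{s'}^c}$ for all $s'\ne s$, hence in $W+H_{T_s}$. The move depends only on its component $y$ in $W$. If $(y,y)\ne0$, then $W\delta_y(s^{-1})=(W\cap y^\perp)+k\,s^{-1}y$. Right multiplication by $s^{-1}$ sends $T_s$ to $T_s\cup\{1\}$, sends $T_{s^{-1}}$ to $T_{s^{-1}}\setminus\{s^{-1}\}$, and preserves the other $T_{s'}$. So the cut of this core is the moved cut. The last claim is immediate.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:field}}]
Choose a cut minimizing $\sum_{s\in S}\dim\rad_{T_s}$. By \eqref{eq:rad}, every vector admissible at a half-tree $E'$ lies in $H_{E'}+H_{E'^c}$. Fix $E$. We show that every $y\in L$ lies in $H_E+H_{E^c}$, by induction on the size of $\mathcal E(y,E)$.

If this set is empty, then $y\in H_E$. Otherwise let $E'$ be a maximal member. Then $y$ is admissible at $E'$, so $y=y_1+y_2$ with $y_1\in H_{E'}$ and $y_2\in H_{E'^c}\subseteq H_{E^c}$. Let $E''\supseteq E$ satisfy $y\in H_{E''}$. Then $E''\not\subseteq E'$, so (T1) gives $E'\subseteq E''$ or $E'^c\subseteq E''$. In both cases $y_1\in H_{E''}$. Hence $\mathcal E(y_1,E)\subseteq\mathcal E(y,E)\setminus\{E'\}$, and the induction hypothesis applies to $y_1$.

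The cut is therefore regular, and Lemma~\ref{lem:reg} provides a core.
\end{proof}

\subsection{Isometries over a field}

Let $V$ be a nonsingular symmetric bilinear space over $k$. A \emph{one-variable element} of $\cU(V)$ is a matrix $\beta(g)$, where $g\in F$ and $\beta(t)$ is an isometry of $V[t^{\pm1}]$ with $\beta(1)=I$. Delays are examples. Let $\cG(V)$ be the subgroup generated by the one-variable elements.

\begin{theorem}\label{thm:gen}
We have $\cU(V)=\cG(V)$.
\end{theorem}

Let $\cI\ne0$ be a finitely generated $k[F]$-submodule of $L$ which is totally isotropic, that is, $\cI\subseteq\cI^\perp$. A core $W$ is \emph{adapted to $\cI$} if $\cI\subseteq N[F]$ for some totally isotropic subspace $N\subseteq W$.

\begin{lemma}\label{lem:iso}
If $u_1,\dots,u_m$ is part of a basis of $L$ and all $\lambda(u_i,u_j)$ vanish, then some core contains $u_1,\dots,u_m$. For $\cI$ as above, $\cI^{\perp\perp}$ is a free totally isotropic direct summand, and some core is adapted to $\cI$.
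\end{lemma}

\begin{proof}
Choose $w_i$ with $\lambda(w_i,u_j)=\delta_{ij}$. Since $F$ has no element of order two, the Gram matrix of the $w_i$ has the form $B+C+C^\star$ with $B$ constant. Replace $w_i$ by $w_i-\sum_jC_{ij}u_j$. The vectors $u_i,w_i$ now have a constant invertible Gram matrix. Their orthogonal complement is a direct summand, so it is free by Cohn's theorem and has a core by Theorem~\ref{thm:field}. Adding the $k$-span of the $u_i,w_i$ gives the required core.

The orthogonal complement of a finitely generated submodule is the kernel of a map from $L$ to a free module. The image of this map is free, so the kernel is a direct summand, and it is free as well. This applies to $\cI^\perp$ and then to $\cI^{\perp\perp}$. The latter contains $\cI$ and is totally isotropic. Apply the first claim to a basis of it.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:gen}}]
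We use induction on $\dim V$, the case $V=0$ being trivial. Call the cores $V\gamma$ and $V\gamma'$ \emph{equivalent} if $\gamma'\gamma^{-1}\in\cG(V)$. By \eqref{eq:cores}, we must show that all cores are equivalent. The relation is invariant under $\cU(V)$, so when comparing two cores we may assume that one of them is $V$.

\emph{Step 1. Two cores sharing a vector $u\neq0$ with $(u,u)=0$ are equivalent.}
Let the cores be $V$ and $V\gamma$. Applying $\eps$ shows that $u\gamma=u$. Choose $w\in V$ with $(u,w)=1$, and let $V_0$ be the orthogonal complement of $u,w$ in $V$. Then $\gamma$ induces an element of $\cU(V_0)$ on $(k[F]u)^\perp/k[F]u$. By induction we may assume that this element is the identity. So $\gamma$ has the form
\[
\tau(z,c):\qquad u\mapsto u,\qquad w\mapsto w+z+cu,\qquad x\mapsto x-\lambda(x,z)u\quad(x\in V_0[F]),
\]
where $z\in V_0[F]$ and $c\in k[F]$ satisfy $\lambda(z,z)+c+c^\star=0$, $\eps(z)=0$ and $\eps(c)=0$. Conversely, every such pair defines an element of $\cU(V)$, and $z$ is additive under products.

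The vector $z$ is a sum of terms $(g-1)v$ with $v\in V_0$. Each $\tau\big((g-1)v,\,(v,v)(g-1)\big)$ is a one-variable element, so we may assume that $z=0$. Then $c$ is a sum of terms $c_g(g-g^{-1})$ with $c_g\in k$. Hence $\tau(0,c)\in\cG(V)$.

\emph{Step 2. All cores adapted to a given $\cI$ are equivalent.}
Fix a member $u_0$ of a basis of $\cI^{\perp\perp}$. If $W\supseteq N$ is adapted to $\cI$, then $\cI^{\perp\perp}\subseteq N[F]$. So $u_0$ is part of a basis of $N[F]$, and this basis is reached from a basis of $N$ by operations \eqref{eq:elem}.

Suppose that a core, say $V$, contains the basis before one such operation. Perform the operation in $V[t^{\pm1}]$ with $t$ in place of $g$. By Lemma~\ref{lem:iso} for the infinite cyclic group, the new basis lies in a core $V\beta(t)$. Substituting $g$ for $t$ shows that the equivalent core $V\beta(g)$ contains the basis after the operation. Repeating this, we find a core equivalent to $W$ which contains $u_0$. Now apply Step 1.

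\emph{Step 3.} We assign an equivalence class of cores to each cut $H$. If $H$ is regular, take the class of its core. Otherwise $\cI(H):=\sum_E\rad_E$ is a nonzero finitely generated submodule, which is totally isotropic by (T1) and (C2). Take the class of the cores adapted to $\cI(H)$.

Let two cuts differ by a move. If neither is regular, their modules $\cI(H)$ are nested by \eqref{eq:rad}, and a core adapted to the larger is adapted to the smaller. If one is regular, we may assume that the move starts there, and Lemma~\ref{lem:reg} applies. Either the two cores differ by a delay, or the new module $\cI(H)$ is $k[F]y$ and the old core is adapted to it. In every case the class is unchanged. By Lemma~\ref{lem:cut}, all cores are equivalent.
\end{proof}

\subsection{Factorization at one prime}

Fix a prime $p$ and put $\cO:=\Z_{(p)}$ and $k:=\Z/p\Z$. A bar denotes reduction modulo $p$. The superscript $\#$ denotes the dual lattice.

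\begin{theorem}\label{thm:local}
Let $V$ be a nonsingular symmetric bilinear space over $\Q$. Let $L\subset V[F]$ be a Hermitian module over $\cO[F]$ with $\Q L=V[F]$. Then there is a product $\gamma$ of delays of $V[F]$ such that $L\gamma=\eps(L)[F]$.
\end{theorem}

We first show that isometries lift from characteristic $p$. The individual delays in the next lemma need not be defined over $\cO$.

\begin{lemma}\label{lem:lift}
Let $J$ be a unimodular $\cO$-lattice. Every element of $\cU(\bar J)$ is the reduction of an element of $\cU(J)$ which is a product of delays over $\Q$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:gen} it suffices to lift one-variable elements, so we may take $F=\langle t\rangle$. Put $L:=J[F]$. For a cut $H$ of $\Q L$, let $P_E:=H_E\cap L$, and let $\bar H_E$ be its image in $\bar L$.

We claim that $\bar H$ is a cut. Conditions (C1)--(C3) are clear. Write $L_Z$ for the vectors supported in $Z\subseteq F$. For every sufficiently large finite set $Z$ we have $P_E=(P_E\cap L_Z)\oplus L_{E\setminus Z}$. The module $P_E\cap L_Z$ is saturated in $L_Z$, so it is a direct summand. Hence a finitely supported functional vanishing on $\bar H_E$ lifts to one vanishing on $P_E$. This proves $\bar H_E^\perp=\bar H_{E^c}$.

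Next, let $H$ be regular and consider a move of $\bar H$ along $\bar y$ at $E$. Since the tree is a line, there is a smallest half-tree $E'\supsetneq E$, and admissibility means $\bar y\in\bar H_{E'}\setminus\bar H_E$. Every lift $y\in P_{E'}$ is then admissible at $E$. As $\bar y\notin\bar H_E$, the module $P_E+\cO y$ is saturated. So the move along $y$ reduces to the given move. The components of these lifts in the nonsingular space $H_{E'}\cap H_E^\perp$ fill a coset of a full lattice. We can therefore choose $y$ so that its component has nonzero norm. By Lemma~\ref{lem:reg}, the new cut is regular and its core arises by a delay.

Now let $\alpha\in\cU(\bar J)$. Connect the cuts of $\bar J$ and $\bar J\alpha$ by moves, and lift them in turn, starting from the cut of $\Q J$. We arrive at the cut $H$ of a core $W=(\Q J)\beta$, where $\beta$ is a product of delays and $\bar H$ is the cut of $\bar J\alpha$. The finitely generated $\cO$-module $L/(P_E+P_{E^c})$ vanishes modulo $p$, so it is zero. Thus the orthogonal projections onto the $H_E$, and hence those onto the $gW$, preserve $L$. So $W\cap L$ is a core of $L$, and \eqref{eq:cores} gives $\beta\in\cU(J)$. The cores $\bar J\bar\beta$ and $\bar J\alpha$ have the same cut, whence $\bar\beta=\alpha$.
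\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:local}}]
Consider the pairs consisting of a full $\cO$-lattice $M\subset V$ and a product $\gamma$ of delays with $M[F]\subseteq L\gamma$. Such pairs exist, and $M\subseteq M^\#$ for each of them. Choose one with $[M^\#:M]$ minimal and replace $L$ by $L\gamma$. Then
\[
M[F]\subseteq L=L^\#\subseteq M^\#[F].
\]
If $M=M^\#$, then $L=M[F]$ and $M=\eps(L)$, as required.

Suppose that $M\ne M^\#$. A Jordan splitting \cite[\S91]{om} gives $M=M'\perp J$ and an integer $j\ge1$ such that $p^{j-1}M'^\#\subseteq M'$, and $J\neq0$ is unimodular for the form $p^{-j}(\cdot,\cdot)$. We give $\bar J$ the reduction of this scaled form. Write $z\in L$ as $z'+z''$ with $z'\in M'^\#[F]$ and $z''\in p^{-j}J[F]$. Define two submodules of $\bar J[F]$:
\[
\cI:=\{\overline{p^jz''}:z\in L\},\qquad \mathcal C:=\{\bar x: x\in J[F],\ x/p\in L\}.
\]
Since $L=L^\#$, we have $\mathcal C=\cI^\perp$. Since $p^{j-1}z''=p^{j-1}z-p^{j-1}z'\in L$, we have $\cI\subseteq\mathcal C$. So $\cI$ is totally isotropic.

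We can arrange that $\mathcal C$ contains a nonzero vector of $\bar J$. This is clear if $\cI=0$. Otherwise Lemma~\ref{lem:iso} and \eqref{eq:cores} give $\alpha\in\cU(\bar J)$ and a totally isotropic subspace $0\ne N\subseteq\bar J$ with $\cI\alpha\subseteq N[F]$. Then $N\subseteq\mathcal C\alpha$. Lift $\alpha$ by Lemma~\ref{lem:lift} and extend the lift by the identity on $M'$. The result is a product of delays which preserves $M[F]$. Applying it to $L$ replaces $\mathcal C$ by $\mathcal C\alpha$.

Thus $x/p\in L$ for some $x\in J\setminus pJ$. The lattice $M+\cO x/p$ contradicts the choice of $M$.
\end{proof}

\subsection{Differences of Hermitian squares}

So far indefiniteness has not been used. It will supply a plane on which the matrices \eqref{eq:mg} act.

Let $M$ be a unimodular $\Z$-lattice and $V:=\Q M$. We use three groups of isometries of $V[F]$:
\begin{itemize}
\item $\Gamma(M)$ consists of those preserving $(\Z[\frac12]M)[F]$;
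\item $K(M)$ consists of those preserving $(\Z_{(2)}M)[F]$;
\item $\cN(M)$ consists of the values $\nu(1)$, where $\nu(T)$ is an isometry with entries in $\Q[T][F]$ and $\nu(0)=I$. Here $T=T^\star$ is a central variable.
\end{itemize}
A \emph{similitude} is an automorphism of $V[F]$ multiplying $\lambda$ by a nonzero rational number, called its \emph{multiplier}. All similitudes normalize $\cN(M)$.

\begin{lemma}\label{lem:quillen}
We have $\cN(M)\subseteq\Gamma(M)K(M)$.
\end{lemma}

\begin{proof}
Write $\nu(T)$ and its inverse in a basis of $M$, and let $d$ be the odd part of a common denominator of their coefficients. Since $\nu(0)=I$, we have $\nu(d^{2^i})\in\Gamma(M)$ for all $i\ge0$. The integers $d^{2^i}$ tend to $1$ in the $2$-adic topology. So $\nu(d^{2^i})^{-1}\nu(1)\in K(M)$ for large $i$.
\end{proof}

There are two indefinite unimodular lattices $M_1$ of rank two. In both cases $\Q M_1$ has a basis $x_1,x_2$ with Gram matrix $\theta\DG(1,-1)$ such that, with $e:=x_1+x_2$ and $f:=x_1-x_2$,
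\begin{equation}\label{eq:planes}
\theta=1,\ \ M_1=\Z x_1+\Z x_2\qquad\text{or}\qquad\theta=\tfrac12,\ \ M_1=\Z e+\Z f.
\end{equation}

\begin{prop}\label{prop:dos}
Every product of delays $\delta_{e+af}(g)$ with $a\in\Z[\frac16]^\times$ and $g\in F$ lies in $\Gamma(M_1)\,\cN(M_1)\,K(M_1)$.
\end{prop}

\begin{proof}
We use the basis $x_1,x_2$ and write $\cN:=\cN(M_1)$. The matrix $m_g(c)$ in \eqref{eq:mg} is a similitude with multiplier $c$. Put $m:=m_1$ and $\delta(g):=\delta_{e+f}(g)=\DG(g,1)$. The matrix $m(a)$ fixes $e$ and multiplies $f$ by $a$, and $m(-1)$ exchanges $x_1$ and $x_2$. Hence
\begin{gather}
\delta_{e+af}(g)=m(a)^{-1}\delta(g)m(a),\label{eq:conj}\\
\delta(h)^{-1}m_g(c)\delta(h)=m_{gh}(c),\qquad m(-1)m_g(c)m(-1)=m_{g^{-1}}(c).\label{eq:norm}
\end{gather}
Let $\Delta$ be the group generated by $m(-1)$ and all $\delta(g)$. Let $G$ be generated by $\Delta$ and $m(-2)$, and let $B(c)$ be generated by the $m_g(c)$ with $g\in F$. By \eqref{eq:norm}, $\Delta$ normalizes each $B(c)$ and contains all $m_g(-1)$.

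For $T\ne0,1$, the commutator $\sigma(T):=m_g(T)\,m(1-T)\,m_g(T)^{-1}m(1-T)^{-1}$ is an isometry. From \eqref{eq:mg} we get
\begin{gather*}
m_g(T)m(1-T)-m(1-T)m_g(T)=T(1-T)(\Pi_g\Pi_1-\Pi_1\Pi_g),\\
T\,m_g(T)^{-1}=TI+(1-T)\Pi_g,\qquad(1-T)\,m(1-T)^{-1}=(1-T)I+T\Pi_1 .
\end{gather*}
The poles therefore cancel:
\begin{equation}\label{eq:stein}
\sigma(T)=I+(\Pi_g\Pi_1-\Pi_1\Pi_g)\big(TI+(1-T)\Pi_g\big)\big((1-T)I+T\Pi_1\big).
\end{equation}
So $\sigma(T)$ is an isometry over $\Q[T][F]$. We have $\sigma(0)=I+Y$ with $Y=-(I-\Pi_g)\Pi_1\Pi_g$ and $Y^2=0$. The matrix $I+TY$ equals $\sigma(0)^T$ for every integer $T$, so it is also an isometry over $\Q[T][F]$. The family $\sigma(3T)\sigma(0)^{-1}(I+TY)$ now shows that $\sigma(3)\in\cN$. In other words, $m(-2)$ commutes with every $m_g(3)$ modulo $\cN$.

It follows that $G$ normalizes $B(3)\cN$, so $G\,B(3)\,\cN$ is a group. It contains all $\delta(g)$ and all $m(a)$ with $a\in\Z[\frac16]^\times$. By \eqref{eq:conj} it contains the given product. Moreover, $B(3)$ lies in the group $\Delta B(-3)$, since $m_g(3)=m_g(-1)m_g(-3)$. Thus the product equals $\eta\nu\kappa$ with $\eta\in G$, $\nu\in\cN$ and $\kappa\in B(-3)$.

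The multiplier of $\eta$ has the form $\pm2^i$ and that of $\kappa$ has the form $(-3)^j$. Their product is $1$, so $\eta$ and $\kappa$ are isometries. Clearly $\eta\in\Gamma(M_1)$. Finally,
\[
m_g(-3)=I-4\Pi_g,\qquad m_g(-3)^{-1}=I-\tfrac43\Pi_g .
\]
In both cases of \eqref{eq:planes}, $4\Pi_g$ maps $M_1[F]$ into $(2\Z x_1+2\Z x_2)[F]\subseteq M_1[F]$. Hence $\kappa\in K(M_1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $L$ be the Hermitian module of $\pA$. By Theorem~\ref{thm:field} we may write $\Q L=V[F]$. The lattice $M:=\eps(L)\subset V$ has Gram matrix $\eps(\pA)$. It is indefinite and unimodular, so $M=M_1\perp M_0$ with $M_1$ as in \eqref{eq:planes}; see \cite[Chapter II]{mh}.

Call a prime $p$ \emph{bad} if $L_{(p)}\ne M_{(p)}[F]$, where the subscript denotes localization. There are finitely many bad primes. If there are none, then $L=M[F]$. We shall remove them by applying isometries of $V[F]$ to $L$.

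\emph{Step 1. Approximation of delays.}
Put $f':=f/(2\theta)$, so that $(e,f')=1$. For $w\in\Q M_0$, define an isometry of $V$ by
\[
x\tau_w:=x+(x,f')w-(x,w)f'-\tfrac12(w,w)(x,f')f'.
\]
The family $\tau_{Tw}$ shows that $\tau_w\in\cN(M)$. A vector $u=e+bf+w$ of nonzero norm equals $(e+af)\tau_w$ with $a=(u,u)/(4\theta)\ne0$. Therefore
\begin{equation}\label{eq:factor}
\delta_u(g)=\tau_w^{-1}\,\delta_{e+af}(g)\,\tau_w .
\end{equation}

Let $p$ be a prime, and let $D\subseteq\Q^\times$ be dense in $\Q_p^\times$. Theorem~\ref{thm:local} gives a product $\gamma$ of delays with
\begin{equation}\label{eq:goodp}
L_{(p)}\gamma=M_{(p)}[F].
\end{equation}
If the delay vectors are changed by a small $p$-adic amount, the new product $\gamma'$ has $(\gamma^{-1}\gamma')^{\pm1}$ close to $I$, so \eqref{eq:goodp} still holds. Also, a delay is unchanged when its vector is scaled. We may therefore assume that each factor of $\gamma$ has the form \eqref{eq:factor} with $a\in D$ and $w\in\Z[1/p]M_0$.

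\emph{Step 2. Odd primes.}
Suppose that the largest bad prime $p$ is odd. The group $D:=\Z[1/p!]^\times$ is dense in $\Q_p^\times$: it contains $p$, the residues $1,\dots,p-1$, and the topological generator $1-p$ of $1+p\Z_p$. With this choice, the matrix $\gamma$ of Step 1 and its inverse have coefficients in $\Z[1/p!]$. Hence all bad primes of $L\gamma$ are smaller than $p$, and $\eps(L\gamma)=M$. Repeating this, we may assume that no odd prime is bad.

\emph{Step 3. The prime $2$.}
The group $D:=\Z[\frac16]^\times$ is dense in $\Q_2^\times$, because $-3$ topologically generates $1+4\Z_2$. Take $\gamma$ as in Step 1 with $p=2$. Modulo the normal subgroup $\cN(M)$, it is a product of delays $\delta_{e+af}(g)$ with $a\in D$. Apply Proposition~\ref{prop:dos}, and extend its three factors by the identity on $M_0$. With Lemma~\ref{lem:quillen} this gives
\[
\gamma\in\Gamma(M)\,\cN(M)\,K(M)=\Gamma(M)K(M).
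\]
Write $\gamma=\eta\kappa$ accordingly. Then $L_{(2)}\eta=M_{(2)}[F]$ by \eqref{eq:goodp}, and $\eta$ preserves $M_{(p)}[F]$ for every odd $p$. So $L\eta=M[F]$.

Thus $\pA=\pU\eps(\pA)\pU^\star$ for some $\pU\in\GL_r(\Z[F])$. Applying $\eps$ shows that $\eps(\pU)$ is an isometry of $\eps(\pA)$. Replacing $\pU$ by $\pU\eps(\pU)^{-1}$ gives \eqref{eq:main}. \qed

\section{Splitting of $4$-Manifolds and Unknotting of Surfaces}\label{sec:top}

\subsection{Proof of Theorem~\ref{thm:mfd}}

We use three known results about closed oriented $4$-manifolds.
\begin{enumerate}
\item If $\pi_1(X)=F$ is free, then $\pi_2(X)$ is a finitely generated free $\Z[F]$-module. Its equivariant intersection form is nonsingular, and its augmentation is the intersection form of $X$ \cite{hil}.
\item Every unimodular symmetric form over $\Z$ is the form of a simply connected manifold. For odd forms both values of the Kirby--Siebenmann invariant occur. For any spin manifold this invariant is the signature divided by $8$, modulo $2$ \cite[Chapter 10]{fq}.
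\item Two manifolds with the same free fundamental group, $w_2$-type and Kirby--Siebenmann invariant are $s$-cobordant if their equivariant forms are isometric. This is the case of free groups in \cite[Theorem C]{hkt}. If the group is infinite cyclic, they are homeomorphic \cite[Theorem 10.7A]{fq}, \cite{sw}.
\end{enumerate}
Since $H_1(X)$ is torsion free and $H^2(F;\Z/2)=0$, the $w_2$-type of $X$ is determined by the parity of its form, and $X$ is spin exactly when the form is even. By (2), there is a simply connected $X_0$ with the same intersection form and Kirby--Siebenmann invariant as $X$. The equivariant form of $X_0\,\#\,n(S^1\times S^3)$ is extended from this intersection form. By (1) and Theorem~\ref{thm:main}, so is that of $X$. Now apply (3). \qed

\subsection{Proof of Theorem~\ref{thm:surf}}

Put $\Lambda:=\Z[t^{\pm1}]$. The following proposition is an algebraic version of the reduction in \cite{hk}. Dual modules are taken in $\Q(t)\otimes_\Lambda L$.

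\begin{prop}\label{prop:surf}
Let $\lambda$ be a nondegenerate Hermitian form on $L=\Lambda^r$ with $L^\#/L\cong(\Lambda/(1-t))^{2q}$. Let $Q$ be the quotient of $L/(1-t)L$ by the radical of its induced form. If $q\ge1$ or $Q$ is indefinite, then
\[
(L,\lambda)\cong Q[t^{\pm1}]\perp\begin{bmatrix}0&1-t\\1-t^{-1}&0\end{bmatrix}^{\perp q}.
\]
\end{prop}

\begin{proof}
The formula $\omega(x,y):=\eps\big((1-t)\lambda(x,y)\big)$ defines a skew-symmetric form on $L^\#/L\cong\Z^{2q}$. It vanishes on $(x,y)$ exactly when $\lambda(x,y)\in\Lambda$. If $\omega(x,\cdot)$ is divisible by a prime $p$, then $(1-t)x\in(1-t)L+pL$, and hence $x\in L+pL^\#$. So $\omega$ is unimodular.

Let $\tilde L\subseteq L^\#$ be the preimage of a Lagrangian summand of $\omega$. Then $\tilde L^\#=\tilde L$. Since $L^\#/\tilde L\cong\Z^q$ with trivial action of $t$, there is a basis $b_1,\dots,b_r$ of $L^\#$ such that
\[
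(1-t)b_1,\ \dots,\ (1-t)b_q,\ b_{q+1},\ \dots,\ b_r
\]
is a basis of $\tilde L$. Thus $\tilde L$ is a Hermitian module. Put $M:=\tilde L/(1-t)\tilde L$, and let $N$ be the image of $(1-t)L^\#$ in $M$. This is a direct summand of rank $q$. As $L=L^{\#\#}$, the module $L$ is the preimage of $N^\perp$ in $\tilde L$. As $(1-t)L^\#\subseteq L$, we have $N\subseteq N^\perp$.

Hence $M$ is the orthogonal sum of a lattice $Q'\cong N^\perp/N\cong Q$ and $q$ planes $\Z e_i+\Z f_i$, where the $e_i$ form a basis of $N$ and $(e_i,f_i)=1$. By hypothesis $M$ is indefinite. Theorem~\ref{thm:main} identifies $\tilde L$ with $M[t^{\pm1}]$, compatibly with $\eps$. Then $L$ is spanned by $Q'$, the $e_i$ and the vectors
\[
f_i':=(1-t^{-1})f_i-(f_i,f_i)e_i .
\]
These satisfy $\lambda(e_i,f_i')=1-t$ and $\lambda(f_i',f_i')=0$.
\end{proof}

Orient $X$ and the two surfaces. Let $L_i$ be the second homology of the infinite cyclic cover of the exterior of $\Sigma_i$, with its equivariant intersection form. Conway and Powell \cite{cp} show that $L_i$ is free, that its form is nondegenerate, and that $L_i^\#/L_i\cong(\Lambda/(1-t))^{2q}$. They also show that inclusion identifies the associated lattice $Q$ with $H_2(X)$. By Proposition~\ref{prop:surf}, there is an isometry $L_0\to L_1$. After composing it with a constant isometry of the summand $Q[t^{\pm1}]$, we may assume that it induces the identity on $H_2(X)$. By \cite[Theorem 1.4]{cp}, the existence of such an isometry implies that $\Sigma_0$ and $\Sigma_1$ are topologically ambiently isotopic. \qed

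\end{document}
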